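\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheoremstyle{st}{12pt}{12pt}{\itshape}{}{\bfseries}{.}{.5em}{(#2) #1}
\newtheoremstyle{rk}{12pt}{12pt}{}{}{\bfseries}{.}{.5em}{(#2) #3}
\numberwithin{equation}{section}
\theoremstyle{st}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{rk}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\re}[1]{\textbf{(\ref{#1})}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\nst}{\#_{\mathrm{st}}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
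\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\LARGE\bf Mirror symmetry, wild ramification,}\smallskip\\
{\LARGE\bf and dual abelian fibrations}

\bigskip

{\small
\begin{quote}
\noindent{\em Abstract.}
Over a finite field of any characteristic, we show that smooth good
minimal models of dual abelian fibrations have the same zeta function,
fiber by fiber. Singular models have the same stringy point counts, and
even non-minimal models have the same pluricanonical rings, up to
truncation. No condition is placed on the degenerate fibers or on the
polarization, although the Hodge numbers of such partners are known to
differ. Thaddeus's equality for orbifolds built from Langlands dual
lattices also survives when the characteristic divides the order of the
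Weyl group, provided that the group being dualized is an abelian
variety. For commuting pairs in $\SL(3)$ and $\PGL(3)$ it fails in
characteristic $3$, and we calculate the discrepancy.
\end{quote}}

According to Strominger, Yau and Zaslow \cite{syz}, the mirror of a
space fibered in tori is fibered in the dual tori. Thaddeus \cite{th}
tested this on orbifolds $((D\otimes\La)\times Z)/W$, where $D$ is a
connected commutative complex algebraic group and $W$ is a finite group
acting on a lattice $\La$ and on a smooth variety $Z$. He proved that
the orbifold $E$-polynomial is unchanged when $\La$ is replaced by its
dual. When $W$ is a Weyl group, this relates spaces of commuting
elements in Langlands dual groups.

Much of the later work concerns the conjecture of Hausel--Thaddeus
\cite{ht} on Higgs bundles in higher genus. It was proved by
Groechenig--Wyss--Ziegler \cite{gwz} using $p$-adic integration, and
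again by Maulik--Shen \cite{ms}. Variants appear in
\cite{fgz,hpl,man,shen}. The proof in \cite{gwz} suggests a reason for
all such equalities: over a local field, an abelian variety and its dual
have the same volume. It applies to tame orbifolds which are torsors
under a group scheme outside codimension $2$, and it compares the two
volumes through an \'etale isogeny.

This paper asks whether duality of the generic fibers is enough by
itself. Small characteristic is the severest test. There the usual
statement is false: Addington--Bragg \cite{ab} found Calabi--Yau
$3$-folds in characteristic $3$, fibered in dual abelian surfaces, whose
Hodge numbers differ. The usual tools are missing too. Every
polarization may be inseparable, the monodromy may be wild, and neither
resolution of singularities nor the canonical bundle formula is
available.

Nevertheless the numbers of points agree. For smooth varieties our main
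result, Theorem \re{main}, reads as follows. {\em Let $f:X\to S$ and
$g:Y\to S$ be projective morphisms from smooth varieties to a normal
variety over a finite field, whose generic fibers are dual abelian
varieties. If $K_X$ and $K_Y$ are semiample over $S$, then corresponding
fibers have the same zeta function, and $Rf_*\Ql$ and $Rg_*\Ql$ are
geometrically isomorphic.} The theorem also allows singularities,
$B$-fields, and generic fibers which are only derived equivalent. In the
last form it gives cases, in every dimension, of the equality of zeta
functions predicted by Orlov's conjecture \cite{or2}, which was proved
for $3$-folds by Honigs \cite{hon}.

Counting points by integration goes back to Weil and Batyrev \cite{bat},
and in the wild case to Yasuda \cite{ya}. The idea of integrating along
the fibers and applying Tate duality is taken from \cite{gwz}. Two
further steps are needed here. The first is to compare the volumes of
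dual fibers, uniformly in a family, without using an isogeny to
transport the measure. This rests on theorems of Overkamp--Suzuki,
McCallum and Moret-Bailly, which we quote. The second is to match the
canonical divisors of $X$ and $Y$. We do not assume that they match. We
deduce it, by detecting the poles of a pluricanonical form from the
growth of its integrals as the ground field is enlarged.

The results fall short of a complete theory in two ways. We compare
minimal models but do not construct them, and we say nothing about
Orlov's conjecture in the absence of an abelian fibration.

Sections 1 and 2 give background on dual fibrations and stringy point
counts. Section 3 compares the volumes of dual abelian varieties, and
section 4 does the same for torsors. The main theorem is proved in
section 5. Section 6 treats Thaddeus's orbifolds in the wild case.
Section 7 evaluates an example showing that the fibers have to be
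proper, and section 8 collects some remarks and questions.

\smallskip\noindent{\em Notation.}
The ground field $k$ is finite, of characteristic $p$ and order $q$.
Varieties are quasi-projective and geometrically integral. We write $k'$
for a variable finite extension of $k$, of order $q'$, and put
$\cO=k'[[t]]$ and $F=k'((t))$. The absolute value with $|t|=1/q'$ is
extended to $\bar F$. The dual of an abelian variety $A$ is $\hat A$,
and $\ell\neq p$ is a prime.

\section{Dual abelian fibrations}

Let $S$ be a normal variety with function field $K$. An {\em abelian
fibration} is a projective morphism $f:X\to S$ from a normal variety,
whose generic fiber $X_K$ is a torsor under an abelian variety $A$ over
$K$. The other fibers may be reducible, non-reduced, or of excess
dimension.

If $f$ has a rational section, its mirror should have generic fiber
$\hat A$. If not, Hausel--Thaddeus \cite{ht} explain that each side
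should carry a $B$-field recording the torsor on the other. The
algebraic form of their definition is the following. A class
$\alpha\in H^2(X,\Gm)$ which vanishes on $X_{K^\sep}$ has, by the
Hochschild--Serre spectral sequence, an image in
$H^1(K,\Pic X_{K^\sep})$. We say that $\alpha$ {\em represents} a torsor
under $\hat A=\Pic^0X_K$ if this is also the image of the class of the
torsor.

\begin{rmk}[Definition]\label{def}
Abelian fibrations $f:X\to S$ and $g:Y\to S$, with abelian varieties $A$
and $B$, are {\em partners} if one of the following holds.

(a) $B=\hat A$, some $\alpha\in H^2(X,\Gm)$ represents $Y_K$, and some
$\beta\in H^2(Y,\Gm)$ represents $X_K$.

(b) There is a Fourier--Mukai equivalence $D^b(X_K)\cong D^b(Y_K)$ over
$K$.
\end{rmk}

If the generic fibers are dual abelian varieties, then (a) holds with
$\alpha=\beta=0$. This is the main case to keep in mind. In (b), the
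equivalence is not required to extend over $S$.

\section{Review of stringy point counts}

Let $V$ be a smooth $n$-dimensional variety over $F$. A nonzero rational
$m$-canonical form $\eta$ defines a measure $|\eta|^{1/m}$ on $V(F)$: if
$\eta=h\,(dx_1\wedge\dots\wedge dx_n)^m$ in local coordinates, it is
$|h|^{1/m}$ times the Haar measure giving $\cO^n$ volume $1$. Proper
closed subvarieties have measure zero, and integrals may be computed
along the fibers of a smooth morphism. See \cite{ya} for these facts and
those below.

Now let $X$ be a normal $\mathbb Q$-Gorenstein variety of dimension $n$
over $k$. A point of $X(\cO)$ is called an {\em arc}, and its image in
$X(k')$ is its {\em center}. If $mK_X$ is Cartier, the measures
$|\eta|^{1/m}$ given by its local generators $\eta$ agree on overlaps.
They define a measure $\mu_X$ on the arcs, in which arcs contained in
the singular locus have measure zero. For $Z\subset X_{k'}$ locally
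closed, the {\em stringy point count} is
$$\nst(X,Z)(k')=q'^{\,n}\,\mu_X\{\mbox{arcs centered in }Z\}.$$
We omit $Z$ when it is all of $X$. If $X$ is smooth, the arcs with a
given center have measure $q'^{-n}$, so this is the number of points of
$Z(k')$. If $X$ has a crepant resolution, it counts the points above
$Z$. In general it is the arithmetic counterpart of the stringy
$E$-function, and it may be infinite.

Call $X$ {\em mild} if it is $\mathbb Q$-Gorenstein and
$$\nst(X,Z)(k')=O(q'^{\,n-1})$$
as $k'$ grows, for every closed subset $Z\neq X$. Smooth varieties are
mild. So is any $X$ with canonical singularities which has a resolution
$\tilde X$, since then $\mu_X\leq\mu_{\tilde X}$. Mildness will be our
substitute for canonical singularities.

\section{The volumes of dual abelian varieties}

Let $A$ be an abelian variety of dimension $d$ over $F$, with N\'eron
model $\cA$. Over some finite extension of $F$ it has a semi-abelian
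model. The line of invariant $d$-forms on $A$ therefore has two norms.
The first gives length $1$ to a generator $\om_0$ of the invariant forms
on $\cA$. The second, the {\em stable norm} $\|\cdot\|$, gives length
$1$ to a generator on the semi-abelian model. It does not depend on the
extension chosen \cite[7.4]{blr}. Chai's {\em base change conductor}
$c(A)$ \cite{chai} measures the difference: $\|\om_0\|=q'^{\,c(A)}$.

We will use three known results about $A$ and $\hat A$.

(i) $c(A)=c(\hat A)$. In equal characteristic this is a theorem of
Overkamp--Suzuki \cite{os}.

(ii) Grothendieck's pairing between the component groups of the special
fibers of the two N\'eron models is perfect. For finite residue fields
this is due to McCallum \cite{mc}; see Suzuki \cite{suz} for all perfect
residue fields.

(iii) If two semi-abelian schemes over a smooth projective curve have
dual abelian varieties as generic fibers, then their Hodge line bundles
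have the same degree. See Moret-Bailly \cite[IX 2.4]{mb}.

\begin{lem}\label{local}
Let $v(A)=\|\om\|^{-1}\int_{A(F)}|\om|$, where $\om$ is any nonzero
invariant $d$-form. Then $v(A)=v(\hat A)$.
\end{lem}

\begin{proof}
Take $\om=\om_0$. Since $A(F)=\cA(\cO)$ and $\cA$ is smooth, the
integral is $q'^{-d}\,\#\cA(k')$. If $\Phi$ is the component group,
Lang's theorem then gives
\begin{equation}\label{neron}
v(A)=q'^{\,-c(A)-d}\;\#\cA^0(k')\;\#\Phi(k').
\end{equation}
The first factor is the same for $\hat A$ by (i). The second is
$q'^{\,d}\det(1-\mathrm{Fr}^{-1})$, where $\mathrm{Fr}$ is the
arithmetic Frobenius acting on the inertia invariants of the rational
$\ell$-adic Tate module. So it is unchanged by any isogeny, separable or
not. For the third, (ii) identifies the invariants of Frobenius on one
component group with the dual of the coinvariants on the other. On a
finite group, invariants and coinvariants have the same order.
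\end{proof}

To use this in a family we must control the stable norms. Let $A$ now be
an abelian variety over $K=k(S)$, and fix nonzero invariant top forms
$\om$ on $A$ and $\hat\om$ on $\hat A$. Choose a smooth affine dense
open set $S^\circ\subset S$ over which both abelian varieties extend to
abelian schemes and both forms to generators. We will shrink $S^\circ$
freely. An arc $b\in S(\cO)$ is {\em general} if its generic point lies
in $S^\circ$. Its generic point then has a fiber $A_b$ over $F$, and we
write
$$\vol A_b=\int_{A_b(F)}|\om|.$$
The center of a general arc can be any point of $S$.

Given two non-negative functions $\phi,\psi$ of general arcs, write
$\phi\approx\psi$ if, after shrinking $S^\circ$, there are a unit $u$ on
$S^\circ$ and an integer $N\geq1$ such that
$$\phi(b)^N=|u(b)|\,\psi(b)^N$$
for every $k'$ and every general arc $b$. This is an equivalence
relation, compatible with products and square roots. The class of
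$\vol A_b$ does not depend on $\om$.

\begin{prop}\label{family}
$\vol A_b\approx\vol\hat A_b$.
\end{prop}

\begin{proof}
By Lemma \re{local}, we must show that
$\|\om\|_b\approx\|\hat\om\|_b$, where the subscript denotes the stable
norm on the fiber over $b$.

By Gabber's lemma \cite{del}, there is an alteration $S'$ of a
projective closure of $S^\circ$ over which $A$ and $\hat A$ extend to
semi-abelian schemes $G$ and $\hat G$. We may take $S'$ normal and
projective. Let $L=\om_G\otimes\om_{\hat G}^{-1}$ be the ratio of their
Hodge line bundles.

We claim that $L$ is torsion. Let $r=\dim S'$; the case $r=0$ is
trivial. On a component of $S'_{\bar k}$, the intersection of $r-1$
general very ample divisors is an irreducible curve meeting the preimage
of $S^\circ$. Applying (iii) to its normalization gives
$L\cdot H_1\cdots H_{r-1}=0$ for all very ample $H_i$, and hence by
linearity for all line bundles $H_i$. In particular
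$L\cdot H^{r-1}=0$ for $H$ ample, and $L^2\cdot H^{r-2}=0$ if $r\geq2$.
By the Hodge index theorem \cite[4.6]{kl}, $L$ belongs to
$\Pic^\tau S'$. This group scheme has finite type, so it has only
finitely many points over a finite field. The claim follows.

Choose a nowhere vanishing section $\theta$ of some power $L^e$, and
define a rational function $w$ on $S'$ by
$(\om\otimes\hat\om^{-1})^e=w\,\theta$. Shrink $S^\circ$ so that $S'$ is
finite and flat over it, say of degree $\delta$, and $w$ is a unit on
its preimage.

Let $b$ be a general arc and let $b'\in S'(\bar F)$ lie above its
generic point. As $S'$ is proper, $b'$ extends over the valuation ring
of a finite extension of $F$. The pullbacks of $G$ and $\hat G$ to this
ring are semi-abelian models of $A_b$ and $\hat A_b$, so they compute
the stable norms. Since $\theta$ pulls back to a generator,
$$|w(b')|=\big(\|\om\|_b/\|\hat\om\|_b\big)^e.$$
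The right-hand side does not depend on $b'$. So if $u\in K$ is the norm
of $w$, then $\|\om\|_b^{e\delta}=|u(b)|\,\|\hat\om\|_b^{e\delta}$.
\end{proof}

\section{Points on the fibers}

An invariant top form on an abelian variety induces one on every torsor
under it. Over $F$, the torsor has the same volume as the abelian
variety if it has a rational point, and volume zero otherwise. So we
need to know when it has a point. Tate duality answers this in the
following form.

\begin{lem}\label{tate}
A torsor $T$ under an abelian variety $B$ over $F$ has an $F$-point if
and only if every $F$-point of $\Pic^0T=\hat B$ is the class of a line
bundle on $T$.
\end{lem}

\begin{proof}
Necessity is standard. A point $\xi\in\hat B(F)$ determines an extension
$E_\xi$ of $B$ by $\Gm$, and hence a boundary map $H^1(F,B)\to\Br F$. By
the duality theorem of Tate and Milne \cite[III 7.8]{mil}, which
includes the $p$-primary part, a class killed by all of these maps is
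zero. If $\xi$ is the class of a line bundle on $T$, then the complement
of its zero section is a torsor under $E_\xi$ lifting $T$. So the
boundary of $[T]$ vanishes.
\end{proof}

\begin{prop}\label{torsors}
If $X$ and $Y$ are partners, then $\dim X=\dim Y$ and
$\vol X_b\approx\vol Y_b$.
\end{prop}

\begin{proof}
Shrink $S^\circ$ so that over it $X$ and $Y$ are torsors under abelian
schemes extending $A$ and $B$. Either condition in \re{def} involves
only finitely many data: in (a), cocycles on a finite Galois cover, and
in (b), two kernels inverse to each other. So after shrinking again, the
condition holds for $X_b$ and $Y_b$ over $F$, for every general arc $b$.
It suffices to show that $\dim A=\dim B$, that
$\vol A_b\approx\vol B_b$, and that $Y_b$ has a point if $X_b$ does. The
converse of the last statement then follows by symmetry.

In case (a), the first statement is clear and the second is Proposition
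\re{family}. Suppose $X_b$ has a point, and use it to identify $X_b$
with $A_b=\Pic^0Y_b$. Let $\gamma\in\Br A_b$ be the obstruction to a
Poincar\'e bundle on $Y_b\times A_b$. Its value at $a\in A_b(F)$
vanishes exactly when $a$ is the class of a line bundle on $Y_b$. In
particular $\gamma(0)=0$.

Over $F^\sep$ there is a Poincar\'e bundle normalized at any chosen
point $y$ of $Y_b$. Those normalized at $y$ and at a conjugate
$\sigma y$ differ by the line bundle on $A_b$ of class
$\pm(\sigma y-y)$. Hence one of $\pm\gamma$ represents $Y_b$. So does
$\alpha$, and therefore $\alpha|_{X_b}$ differs from $\pm\gamma$ by an
element of $\Br F$. Now $f$ is proper, so every $F$-point of $X_b$
extends to an arc of $X$. Since $\Br\cO=0$, the class $\alpha$ vanishes
at all such points. Thus $\gamma$ is constant on $A_b(F)$, and hence
zero. By Lemma \re{tate}, $Y_b$ has a point.

In case (b) we use a theorem of Orlov \cite[\S2]{or1}. A point
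$(a,\zeta)\in A\times\hat A$ acts on $D^b(A)$ by translation by $a$ and
tensor product with $\zeta$. Conjugation by an equivalence
$D^b(A)\cong D^b(B)$ takes these functors to functors of the same kind,
and the resulting map $A\times\hat A\to B\times\hat B$ is an isomorphism
of abelian varieties. Apply this over $K^\sep$, where the torsors are
trivial. The isomorphism is characterized by the equivalence, so it
commutes with the Galois group and descends to $K$. Therefore
$\dim A=\dim B$, and by Proposition \re{family},
$$(\vol A_b)^2\approx\vol A_b\,\vol\hat A_b
\approx\vol B_b\,\vol\hat B_b\approx(\vol B_b)^2.$$

The same construction applies over $F$. Given $\xi\in\hat B_b(F)$, let
$(a,\zeta)$ be the $F$-point corresponding to $(0,\xi)$. If $X_b$ has a
point, then $\zeta$ is the class of a line bundle, so $(a,\zeta)$ acts
by an autoequivalence of $D^b(X_b)$ defined over $F$. Conjugate it to an
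autoequivalence of $D^b(Y_b)$ and apply this to the structure sheaf. The
result becomes a line bundle of class $\xi$ over $F^\sep$, so it is
already a line bundle over $F$. By Lemma \re{tate}, $Y_b$ has a point.
\end{proof}

The last argument is close to the local vanishing of the class $c_\lambda$
of Poonen--Stoll \cite[\S4]{ps}. It is special to local fields: over
$\mathbb Q$, an abelian variety can be derived equivalent to a torsor
with no point \cite{aafh}.

\section{Equality of the stringy point counts}

We can now prove the main result.

\begin{thm}\label{main}
Let $f:X\to S$ and $g:Y\to S$ be partners, with $X$ and $Y$ mild.

{\rm(1)} For some $N\geq1$, there is an isomorphism of sheaves of graded
algebras on $S$
$$\bigoplus_{N|m}f_*\cO_X(mK_X)\;\cong\;\bigoplus_{N|m}g_*\cO_Y(mK_Y),$$
where $m$ runs over non-negative multiples of $N$.

{\rm(2)} If $K_X$ and $K_Y$ are semiample over $S$, then for every $k'$
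and every $s\in S(k')$,
$$\nst(X,f^{-1}(s))(k')=\nst(Y,g^{-1}(s))(k').$$

{\rm(3)} If in addition $X$ and $Y$ are smooth, then they have the same
zeta function, and $Rf_*\Ql\cong Rg_*\Ql$ on $S_{\bar k}$.
\end{thm}

The plan is to match pluricanonical forms on $X$ and $Y$ so that their
measures have the same direct image on $S$, and then to show that this
direct image decides whether a form is regular.

Let $n=\dim X=\dim Y$. Fix invariant top forms $\om$ and $\om'$ on $X_K$
and $Y_K$. By Proposition \re{torsors}, there are $u\in K^\times$ and
$N\geq1$ with $(\vol X_b)^N=|u(b)|\,(\vol Y_b)^N$ for all general arcs.
After replacing $u$ by a power, we may assume that $NK_X$ and $NK_Y$ are
Cartier.

Let $m$ be a positive multiple of $N$. A rational $m$-canonical form on
$X$ which is regular on the generic fiber can be written uniquely as
$\eta=\sigma\otimes\om^m$, where $\sigma$ is a rational $m$-canonical
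form on $S$. Define its {\em transform} to be
$$\eta'=u^{m/N}\sigma\otimes\om'^{\,m}.$$
This is a $K$-linear bijection onto the forms of the same kind on $Y$,
and it respects products.

\begin{lem}\label{push}
For $\eta\neq0$, the measures $f_*|\eta|^{1/m}$ and $g_*|\eta'|^{1/m}$
on $S(\cO)$ are equal.
\end{lem}

\begin{proof}
Arcs which are not general have measure zero for both. Since $f$ is
proper, the arcs of $X$ above a general arc $b$ are all the points of
$X_b(F)$. Integrating along the fibers gives
$f_*|\eta|^{1/m}=(\vol X_b)\,|\sigma|^{1/m}$. Likewise
$g_*|\eta'|^{1/m}=|u(b)|^{1/N}(\vol Y_b)\,|\sigma|^{1/m}$.
\end{proof}

\begin{lem}\label{poles}
Let $V$ be an open subset of a mild variety of dimension $n$, with
$mK_V$ Cartier. Let $\eta\neq0$ be a rational $m$-canonical form on $V$
which is regular outside a closed subset $Z\neq V$, and let $I(k')$ be
the integral of $|\eta|^{1/m}$ over the arcs centered in $Z$. Then
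$\eta$ is regular on $V$ if and only if $I(k')=O(1/q')$.
\end{lem}

\begin{proof}
If $\eta$ is regular, then $|\eta|^{1/m}\leq\mu_V$. Hence
$I(k')\leq q'^{-n}\nst(V,Z)(k')$, which is $O(1/q')$ by mildness.

If not, then since $V$ is normal, $\eta$ has a pole along a prime
divisor $E\subset Z$. Let $E^\circ$ be the dense open subset of $E$
consisting of smooth points of $V$ which are not on the divisor of
zeroes of $\eta$. Near $x\in E^\circ(k')$, the form $\eta$ is a
generator divided by a regular function vanishing at $x$. On arcs
centered at $x$ that function has absolute value at most $1/q'$, so
these arcs contribute at least $q'^{\,1/m-n}$ to $I(k')$. When $k'$ is
large and a geometric component of $E$ is defined over it, $E^\circ(k')$
has at least $q'^{\,n-1}/2$ points by the Lang--Weil estimate. For such
$k'$ we get $I(k')\geq q'^{\,1/m-1}/2$, which is not $O(1/q')$.
\end{proof}

\begin{proof}[Proof of Theorem \re{main}]
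(1) Let $U\subset S$ be a nonempty open set and let $\eta\neq0$ be
regular on the generic fiber. There is a closed subset $C\neq U$ of $U$
such that $\eta$ and $\eta'$ are both regular over $U\setminus C$. By
Lemma \re{push}, the integral of $|\eta|^{1/m}$ over the arcs centered
in $f^{-1}(C)$ equals that of $|\eta'|^{1/m}$ over the arcs centered in
$g^{-1}(C)$, for every $k'$. By Lemma \re{poles}, $\eta$ is regular on
$f^{-1}(U)$ if and only if $\eta'$ is regular on $g^{-1}(U)$. So the
transform is the required isomorphism in positive degrees. In degree
zero both sides are $\cO_S$, as $S$ is normal.

(2) Choose a multiple $m$ of $N$ such that $mK_X$ and $mK_Y$ are both
generated by their sections over $S$. On an affine open set
$U\subset S$ containing $s$, let $\eta_1,\dots,\eta_r$ be nonzero
generators of $f_*\cO_X(mK_X)$. By (1), their transforms generate
$g_*\cO_Y(mK_Y)$. At every point of $f^{-1}(U)$, all the $\eta_i$ are
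regular and one of them generates $\cO_X(mK_X)$. The same holds on
$g^{-1}(U)$. So on arcs over $U$,
$$\mu_X=\max_i|\eta_i/\eta_1|^{1/m}\cdot|\eta_1|^{1/m},\qquad
\mu_Y=\max_i|\eta'_i/\eta'_1|^{1/m}\cdot|\eta'_1|^{1/m}.$$
Because the transform is $K$-linear, $\eta_i/\eta_1$ and
$\eta'_i/\eta'_1$ are the same rational function on $S$. Lemma \re{push}
therefore gives $f_*\mu_X=g_*\mu_Y$ on $U(\cO)$. Evaluate both sides on
the arcs centered at $s$.

(3) Here (2) says that $f^{-1}(s)$ and $g^{-1}(s)$ have the same number
of points for all $k'$ and $s$. Summing over $s$ gives the equality of
zeta functions. By the trace formula, $Rf_*\Ql$ and $Rg_*\Ql$ have the
same trace functions, so they have the same class in the Grothendieck
group \cite[1.1.2]{lau}. Both are pure of weight $0$, since $X$ and $Y$
are smooth and $f$ and $g$ are proper. Their $i$th perverse cohomology
sheaves are pure of weight $i$, so no cancellation occurs between
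different $i$, and these sheaves have isomorphic semisimplifications.
Over $\bar k$, a pure complex is the sum of its shifted perverse
cohomology sheaves, and these are semisimple \cite[5.3.8, 5.4.5]{bbd}.
\end{proof}

In particular, the Calabi--Yau condition passes from one partner to the
other.

\begin{cor}
Mild projective partners $X$ and $Y$ have the same Kodaira dimension. If
$K_X$ is torsion and $K_Y$ is semiample over $S$, then $K_Y$ is torsion.
\end{cor}

\begin{proof}
The first statement follows by taking global sections in \re{main}(1).
For the second, $g_*\cO_Y(mK_Y)\cong\cO_S$ for sufficiently divisible
$m$, so $\cO_Y(mK_Y)$ is generated by a single section.
\end{proof}

\section{Wild orbifolds}

Quotients by groups of order divisible by $p$ need not be canonical, or
even log canonical \cite{ya}. So Theorem \re{main} does not directly
cover the orbifolds of \cite{th}. But their measures are explicit, and
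Lemma \re{local} can be applied to them with no condition on the
singularities.

Let a finite group $W$ act faithfully on a smooth variety $V$ of
dimension $n$. A suitable power of the canonical bundle of $V$ descends
to $V/W$, and its local generators define a measure on arcs as in \S2.
This gives a stringy point count $\nst(V/W)$, which is that of \S2 if
$W$ acts freely in codimension $1$. It is the invariant studied in
\cite{ya}.

It can be written as a sum over twisted sectors. A continuous
homomorphism $\rho:\Gal(F^\sep/F)\to W$ defines a twist $V_\rho$ of $V$
over $F$, with $V_\rho(F)\subset V(F^\sep)$. Call a point {\em integral}
if it extends over the valuation ring of $F^\sep$. At such a point, the
top forms have a norm $\|\cdot\|$ for which a local generator on $V$ has
length $1$. Let $v(V_\rho)$ be the volume of the integral points of
$V_\rho(F)$ for the measure $|\eta|/\|\eta\|$, which does not depend on
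the rational top form $\eta$.

An $F$-point of $V/W$ outside the branch locus has $|W|$ lifts to
$V(F^\sep)$, and each lift lies in $V_\rho(F)$ for exactly one $\rho$.
The lifts are integral if and only if the point comes from an arc, since
$V\to V/W$ is finite. Outside the branch locus the maps $V_\rho\to V/W$
are \'etale and preserve the measures locally. There are countably many
$\rho$, so
\begin{equation}\label{sectors}
\nst(V/W)(k')=\frac{q'^{\,n}}{|W|}\sum_\rho v(V_\rho).
\end{equation}
When $p$ is prime to $|W|$ this is a finite sum, parallel to the one
defining the orbifold $E$-polynomial. Otherwise it has infinitely many
terms.

\begin{thm}\label{wild}
Let $W$ be a finite group of any order, acting on an abelian variety $A$
over $k$ by group automorphisms, and on $\hat A$ by the contragredient
action. Let $Z$ be a smooth variety with a $W$-action, such that $W$
acts faithfully on $A\times Z$. Then for every $k'$,
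$$\nst\big((A\times Z)/W\big)(k')=\nst\big((\hat A\times Z)/W\big)(k').$$
In particular, one side is finite if and only if the other is.
\end{thm}

\begin{proof}
We compare the sums \re{sectors} one $\rho$ at a time. The twist of a
product is the product of the twists, so
$v((A\times Z)_\rho)=v(A_\rho)\,v(Z_\rho)$. The twist $A_\rho$ is an
abelian variety over $F$, with dual $(\hat A)_\rho$. All its points are
integral, as $A$ is proper. Over the field cut out by $\rho$ it has the
constant abelian scheme as a model, so $\|\cdot\|$ is its stable norm.
Hence $v(A_\rho)$ is the quantity of Lemma \re{local}, and it equals
$v((\hat A)_\rho)$.
\end{proof}

For example, let $\La$ and $\hat\La$ be the cocharacter lattices of
Langlands dual groups, with Weyl group $W$, and let $C$ and $D$ be
elliptic curves. Then $D\otimes\La$ and $D\otimes\hat\La$ are dual. Two
applications of the theorem show that the three spaces
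$$\frac{(C\times D)\otimes\La}{W},\qquad
\frac{(C\otimes\La)\times(D\otimes\hat\La)}{W},\qquad
\frac{(C\times D)\otimes\hat\La}{W}$$
of \cite[\S3]{th} have the same stringy point counts in every
characteristic.

\section{Evaluation for commuting pairs in $\SL(3)$}

Over $\mathbb C$, Thaddeus's theorem also holds with $\Gm\times\Gm$ in
place of $D$. It then compares the spaces $(H\times H)/W$, where $H$ is
a maximal torus, which normalize the identity components of the spaces
of commuting pairs. This part of the theorem has no wild analogue.

\begin{prop}
Let $p=3$, and let $H$ and $\hat H$ be split maximal tori of $\SL(3)$
and $\PGL(3)$. Both stringy point counts below are finite, and
$$\nst\Big(\frac{\hat H\times\hat H}{S_3}\Big)(k)
-\nst\Big(\frac{H\times H}{S_3}\Big)(k)
=8q^2-\frac{4q^3}{q^2+1}.$$
\end{prop}

The difference is positive for every $q$, so it cannot be removed by
enlarging the ground field.

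\begin{proof}
Take $k'=k$. Fix $\rho:\Gal(F^\sep/F)\to S_3$, and let $I\subset S_3$ be
the image of inertia. Let $T$ be $H_\rho$ or $\hat H_\rho$. Its
cocharacter lattice $\La$ is the root lattice $Q$ or the weight lattice
$P$ of type $A_2$, respectively. The integral points of $T$ form the
maximal compact subgroup of $T(F)$. This is $\cT(\cO)$, where $\cT$ is
the N\'eron model of finite type, whose component group $\Phi$ is the
torsion in the coinvariants $\La_I$ \cite{hr}. As in \re{neron},
$$v(T)=q^{-c(T)-2}\;\#\cT^0(k)\;\#\Phi(k).$$
By the theorem of Chai--Yu and de Shalit \cite{cy}, $2c(T)$ is the Artin
conductor $a(\rho)$ of $\La\otimes\mathbb Q$. This is the valuation of
the discriminant of the cubic algebra defined by $\rho$. The factor
$\#\cT^0(k)$ also depends only on $\La\otimes\mathbb Q$. So the two
sides can differ only through $\#\Phi(k)$.

A transposition permutes a basis of $Q$ and a basis of $P$. Hence
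$\Phi=0$ on both sides if $|I|\leq2$, and there are only finitely many
such $\rho$.

Otherwise $I$ contains $\Z/3$, and $\rho$ defines a totally ramified
cubic extension. Then the special fiber of $\cT^0$ is unipotent and has
$q^2$ points. For $\PGL(3)$ we have $\Phi=P/Q$, on which $S_3$ acts
trivially, so $\#\Phi(k)=3$. For $\SL(3)$, the coinvariants of $\Z/3$ on
$Q$ have order $3$ and are generated by any root, so transpositions act
on them by $-1$. Thus $\#\Phi(k)=3$ if $\rho$ has image $\Z/3$, but
$\#\Phi(k)=1$ if $\rho$ is surjective. By \re{sectors}, the difference
we want is
$$(3^2-1)\,q^4\,(M-M_{\mathrm{cyc}}),$$
where $M=\frac16\sum q^{-a(\rho)}$ is summed over all totally ramified
$\rho$, and $M_{\mathrm{cyc}}$ over those with image $\Z/3$.

Serre's mass formula \cite{ser} gives $M=q^{-2}$, which also proves
finiteness. By Artin--Schreier theory, the ramified homomorphisms to
$\Z/3$ are classified by an unramified part and a nonzero polynomial in
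$t^{-1}$ with exponents prime to $3$. Those for which the polynomial has
degree $j$ number $3(q-1)q^{\,j-1-\lfloor j/3\rfloor}$ and have
$a(\rho)=2(j+1)$. Therefore
$$M_{\mathrm{cyc}}
=\frac{q-1}{2q^3}\sum_{3\nmid j}q^{-j-\lfloor j/3\rfloor}
=\frac{q-1}{2q^3}\cdot\frac{q^{-1}+q^{-2}}{1-q^{-4}}
=\frac1{2q(q^2+1)},$$
and the formula follows.
\end{proof}

The contrast with Theorem \re{wild} comes from the component groups.
Thaddeus's proof rests on a duality between the components of the fixed
loci of a single element of $W$, that is, of a cyclic group. Wild
inertia need not be cyclic, and for dual tori the component groups can
then have different orders. For dual abelian varieties, Grothendieck's
pairing keeps them in duality whatever the inertia.

\section{Some final remarks}

\begin{rmk}[Other ground fields]
Definition \re{def} makes sense over any field. A pair of smooth
projective partners, with canonical divisors semiample over $S$, can be
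spread out over a finitely generated ring and specialized to a finite
field. Theorem \re{main} then shows that they have the same $\ell$-adic
Betti numbers. In characteristic zero the Hodge numbers can be recovered
from the point counts as well \cite{ito}. In characteristic $p$ the
example of \cite{ab} shows that they cannot.
\end{rmk}

\begin{rmk}[Existence of the mirror]
Suppose $X$ is smooth, with $K_X$ trivial and generic fiber $A$. Theorem
\re{main} determines the stringy point count of every fiber of any mild
model of $\hat A$ whose canonical divisor is semiample over $S$. In
particular these counts are integers. We do not know whether such a
model always exists in characteristic $p$.
\end{rmk}

\begin{rmk}[Additive fibers]
In characteristic $p$, a fibration of a smooth variety can have a
singular generic fiber, as happens for quasi-elliptic surfaces. Its
smooth locus may then be a torsor under a wound unipotent group. To
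extend Theorem \re{main} to such fibrations one would need a replacement
for Proposition \re{torsors}. Additive groups also obstruct the
extension of Theorem \re{wild} to Thaddeus's Dolbeault spaces
$(T^*C\otimes\La)/W$. The theorem applies if the same representation of
$W$ is used as $Z$ on both sides, but $\La\otimes k$ and
$\hat\La\otimes k$ need not be isomorphic when $p$ divides $|W|$. We
leave both cases open.
\end{rmk}

\end{document}
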